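\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\pb}{\bar\partial}
\newcommand{\na}{\nabla}
\newcommand{\z}{\zeta}
\newcommand{\e}{\epsilon}
\newcommand{\n}[1]{\lVert #1\rVert}
\newcommand{\tn}[1]{|\kern-1pt|\kern-1pt| #1 |\kern-1pt|\kern-1pt|}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\begin{document}
\title[Determination of a square integrable Yang--Mills potential]{Unique determination of a square integrable Yang--Mills potential from boundary data}
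\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let the operator $-(\na+iA)^2+q$ act on $\C^m$-valued functions in a domain in $\R^n$, $n\ge3$. We prove that the Dirichlet-to-Neumann map determines the Hermitian matrix potential $A$ up to a unitary gauge transformation, assuming of $A$ only that it is square integrable. This is the condition under which smooth functions have finite energy, and it is weaker than the scale-invariant condition $A\in L^n$. The electric potential may be any matrix function in $L^{n/2}$. It is determined as well if it lies in $L^2$, which is automatic for $n\geq4$. No smallness is required. The non-abelian part of the proof rests on a dimension count, which forces the amplitudes of complex geometrical optics solutions on tangent planes and spheres to agree.
\end{abstract}
\maketitle

\section{Boundary data for Yang--Mills potentials}
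A particle with $m$ internal states in an external gauge field is described by the operator
\[L_{A,q}u=-\na_A^2u+qu,\qquad \na_A=\na+iA.\]
The function $u$ takes values in $\C^m$, the $n$ components of $A$ are Hermitian $m\times m$ matrices, and $q$ is a complex $m\times m$ matrix. When $m=1$ this is the magnetic Schr\"odinger operator.

For an open set $U$, let $H^1_A(U)$ be the space of $u\in L^2(U)$ with $\na_Au\in L^2(U)$, and let $H^1_{A,0}(U)$ be the closure of $C_0^\infty(U)$ in it. Weak solutions are defined through the form
\[\cE_U(u,v)=\int_U(\na_Au\cdot\overline{\na_Av}+qu\cdot\bar v)\,dx.\]
Let $\Omega$ be bounded, let $A\in L^2(\Omega)$ and $q\in L^{n/2}(\Omega)$, and suppose that zero is not a Dirichlet eigenvalue. Then each $f\in C^\infty(\overline\Omega)$ determines a solution $u_f\in f+H^1_{A,0}(\Omega)$. The Dirichlet-to-Neumann map is the form
\[\Lambda_{A,q}(f,f')=\cE_\Omega(u_f,f'),\qquad f,f'\in C^\infty(\overline\Omega;\C^m).\]

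\begin{theorem}\label{main}
Let $n\geq3$ and $m\geq1$, and let $\Omega\subset\R^n$ be a bounded Lipschitz domain such that $\R^n\setminus\overline\Omega$ is connected. For $j=1,2$, let $A_j\in L^2(\Omega)$ be Hermitian, let $q_j\in L^{n/2}(\Omega)$, and suppose that zero is not a Dirichlet eigenvalue of $L_{A_j,q_j}$. If $\Lambda_{A_1,q_1}=\Lambda_{A_2,q_2}$, then there is $g\in H^1(\Omega;U(m))$, equal to $I$ on $\partial\Omega$, such that
\[A_2=g^{-1}A_1g-ig^{-1}\na g.\]
If $q_1,q_2\in L^2(\Omega)$, as is always the case for $n\geq4$, then also $q_2=g^{-1}q_1g$.
\end{theorem}

Pairs related by such a $g$ have the same boundary data, so the gauge ambiguity is unavoidable. The hypothesis on $A$ is the weakest one for which the form $\cE_\Omega$ is finite on smooth functions. It permits, for instance, a dense set of monopole-type singularities in $\R^3$, provided their $L^2$ norms are summable.

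The problem goes back to Calder\'on~\cite{Cal}. For $A=0$ it was solved by Sylvester and Uhlmann~\cite{SU} with complex geometrical optics (CGO) solutions. For $m=1$, Sun~\cite{Sun} treated small magnetic fields, Nakamura, Sun and Uhlmann~\cite{NSU} treated arbitrary smooth ones, and Krupchyk and Uhlmann~\cite{KU} reached $A,q\in L^\infty$. Haberman~\cite{Hab} admitted unbounded potentials in three dimensions, taking $A$ small in $W^{s,3}$ for some $s>0$, and raised the problem of removing the smallness and the differentiability. Theorem~\ref{main} removes both, and lowers the exponent from the scale-invariant value $n$ to $2$. Our class of electric potentials is smaller than the class $W^{-1,3}$ of~\cite{Hab}, so in that respect the two results are not comparable.

For $m\geq2$ and $n\geq3$, uniqueness is due to Eskin~\cite{Esk} when the coefficients have sufficiently many derivatives. See~\cite{Cek} for connections on manifolds. The recent solution of the anisotropic Calder\'on problem~\cite{OAI} has led to theorems for smooth connections with data on an arbitrary part of the boundary; see~\cite{CFKU} and its references. Here we use the whole boundary and the Euclidean metric.

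The closest work at low regularity is that of Chen, Jiang, Liu and Tao~\cite{CJLT1,CJLT2}, who proved uniqueness for scalar conductivities in $W^{1,n}$ and then in $W^{1,2}$. They observed that the conjugated operator at frequency $\tau$ need not be inverted. One may impose $o(\tau^{n-2})$ linear conditions, because there are about $\tau^{n-2}$ independent CGO solutions with a given exponential weight. We use this idea.

There are two obstacles to Theorem~\ref{main}. The first is that $L_{A,q}$ is not a perturbation of the Laplacian, and its form domain need not be $H^1$. For general first-order terms, unique continuation holds in $L^n$~\cite{Wol} and fails in every $L^p$ with $p<n$~\cite{KT}. We prove a Carleman estimate on a subspace of codimension $\e\tau^{n-2}$, in a weighted norm built from the coefficients. It produces CGO solutions whose remainders tend to zero in the mean.

The second obstacle is specific to systems. The CGO solutions give, for almost every complex null vector $\z$, a solution $g(x,\z)$ of
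\[\z\cdot(\na g+iA_1g-igA_2)=0,\qquad g=I\text{ for large }x,\]
on almost every plane parallel to the real and imaginary parts of $\z$. When $m=1$ one takes a logarithm and applies the Fourier transform. When $m\geq2$, Eskin's argument differentiates the equation to show that $g$ is holomorphic in $\z$, and then applies Liouville's theorem. For $A\in L^2$ the norms of $A$ on planes are unbounded, and $g$ is not even known to be locally integrable. It is then unclear how the equations on individual planes could exclude jumps or poles along an exceptional set of planes.

We return instead to the second-order equation. By conformal invariance there are similar functions $g$ on spheres. We show that the functions on a plane and on a sphere agree at a point of tangency. If they did not, there would be more independent pairs of solutions, equal outside $\Omega$, than the number of spherical harmonics allows. Subtracting the equations on the plane and on the sphere now gives the Cauchy--Riemann equation in $\z$. It also gives a bound for derivatives in $\z$ that is linear in $\int|A|^2$, and this bound is enough for Liouville's theorem.

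Section~\ref{linkedsec} puts the two assertions of the theorem into a common form, and Section~\ref{transport} treats the transport equation on a plane. The Carleman estimate occupies Sections~\ref{rank} and~\ref{carleman}, and the CGO solutions are constructed in Section~\ref{cgo}. Section~\ref{spheres} contains the dimension count and Section~\ref{liouville} the Liouville theorem. The proof is completed in Section~\ref{proof}.

\section{Linked systems}\label{linkedsec}
All coefficients are extended by zero to $\R^n$. The following facts are standard; see~\cite{Sim,HSU}.

\begin{lemma}\label{basic}
Let $A\in L^2(\R^n)$ be Hermitian. If $u\in H^1_A(\R^n)$, then $|\na|u||\le|\na_Au|$. The space $C_0^\infty$ is dense in $H^1_A(\R^n)$. The operator $H=\na_A^*\na_A$ satisfies $|e^{-tH}u|\le e^{t\Delta}|u|$.
\end{lemma}
\begin{proof}
Since $Au\in L^1$, we have $u\in W^{1,1}_{\rm loc}$. Put $u_\e=(|u|^2+\e^2)^{1/2}$. As $A$ is Hermitian, $u_\e\na u_\e=\Re(\na_Au\cdot\bar u)$, which gives the first assertion. It follows that $u\min(1,M/|u|)\to u$ in $H^1_A$ as $M\to\infty$. A bounded element of $H^1_A$ lies in $H^1$. Its mollifications converge in $H^1$ and boundedly almost everywhere, hence in $H^1_A$. With a cutoff, this proves density.

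If $(H+\lambda)u=f$ with $\lambda>0$, test against $\psi u/u_\e$ with $\psi\geq0$ and let $\e\to0$. This gives $(-\Delta+\lambda)|u|\le|f|$. Thus the resolvent of $H$ is dominated by that of $-\Delta$, and taking powers gives the statement for the semigroup.
\end{proof}

In particular the Sobolev inequality holds with $\na_A$ in place of $\na$, and potentials in $L^{n/2}$ are infinitesimally form bounded. A bounded set in $H^1_A$ is locally bounded in $W^{1,1}\cap L^{2n/(n-2)}$, so it is locally precompact in $L^2$.

\begin{lemma}\label{glue}
Assume the hypotheses of Theorem~\ref{main}, and let $B\supset\overline\Omega$ be a ball. For every solution $u_2\in H^1_{A_2}(B)$ of $L_{A_2,q_2}u_2=0$ there is a solution $u_1\in H^1_{A_1}(B)$ of $L_{A_1,q_1}u_1=0$ with $u_1=u_2$ outside $\Omega$.
\end{lemma}
\begin{proof}
Let $\cE_j$ be the form of $L_{A_j,q_j}$ on $B$. For $f\in C^\infty(\overline B)$, let $S_jf\in f+H^1_{A_j,0}(\Omega)$ solve the $j$th equation in $\Omega$. By hypothesis,
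\begin{equation}\label{sameform}
\cE_1(S_1f,f')=\cE_2(S_2f,f'),\qquad f,f'\in C^\infty(\overline B).
\end{equation}
The map $S_2$ is bounded on $H^1_{A_2}(B)$. Since $\cE_1(S_1f,S_1f)=\cE_1(S_1f,f)$, G\aa rding's inequality and~\eqref{sameform} give
\[\n{S_1f}_{H^1_{A_1}(B)}\le C\n{f}_{H^1_{A_2}(B)}+C\n{S_1f}_2.\]
The last term can be dropped. Otherwise compactness would give a nonzero $u\in H^1_{A_1}(B)$ that solves the first equation in $\Omega$ and vanishes outside. Hardy's inequality for $|u|\in H_0^1(\Omega)$ allows us to cut $u$ off near $\partial\Omega$, so $u\in H^1_{A_1,0}(\Omega)$, a contradiction.

Hence $S_1$ extends continuously to $H^1_{A_2}(B)$. Since $S_2u_2=u_2$, the function $u_1=S_1u_2$ has the required properties by~\eqref{sameform}.
\end{proof}

Fix balls $B_0\Subset B_1\Subset B$. We call an operator on $\C^d$-valued functions \emph{admissible} if it has the form
\[\cL=L_{A,q}+\tau W,\]
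where $\tau>0$ is a parameter, $A\in L^2$ is Hermitian, $q\in L^{n/2}$, $W\in L^2\cap L^{n/2}$, and all three are supported in $B_0$. The adjoint of an admissible operator is admissible. A \emph{solution} is a weak solution in $H^1_A(B)$. Throughout,
\[a=|A|+|q|^{1/2}+|W|\in L^2.\]

Suppose now that $d=2m$, that $u=(u',u'')$, and that
\[\cL u=(L_{A',q'}u',\ L_{A'',q''}u''+\tau wu').\]
Let $J$ be $0$ or $I$, and assume that $w=0$ if $J=I$. We call $\cL$ \emph{linked} if, for every $\tau$, each solution of $L_{A',q'}u'=0$ is the first component of a solution of $\cL u=0$ with $u''=Ju'$ outside $B_0$.

Lemma~\ref{glue} gives a linked system with $J=I$, whose solutions are the pairs $(u_2,u_1)$. Once $A_1=A_2$, the pairs $(u_2,\tau(u_1-u_2))$ solve a linked system with $J=0$ and $w=q_1-q_2$.

\section{A transport equation}\label{transport}
Let $\cN=\{\z\in\C^n\setminus0:\z\cdot\z=0\}$. For $\z=k+i\eta\in\cN$, a \emph{$\z$-plane} is an affine plane parallel to $k$ and $\eta$. We have
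\begin{equation}\label{conj}
e^{-\tau\z\cdot x}\cL(e^{\tau\z\cdot x}c)=L_{A,q}c-\tau(2\z\cdot\na_Ac-Wc),
\end{equation}
which leads to the transport equation
\begin{equation}\label{te}
2\z\cdot\na_Ac=Wc.
\end{equation}
In the coordinate $z=\z\cdot x/|k|$ on a $\z$-plane, this reads $\pb c=\alpha c$ with $|\alpha|\le C_ka$. Thus $\alpha\in L^2$ on almost every $\z$-plane. We write $\cC$ for the Cauchy transform, which inverts $\pb$ and maps $L^{2p/(p+2)}(\C)$ to $L^p(\C)$ for $2<p<\infty$.

\begin{lemma}\label{frame}
Let $\alpha\in L^2(\C;\C^{d\times d})$. Every $L^4_{\rm loc}$ solution of $\pb c=\alpha c$ lies in $W^{1,s}_{\rm loc}$ for all $s<2$. There is an invertible matrix solution $F$ on $\C$ whose inverse has the same regularity. The solutions on any open set are the products $Ff$ with $f$ holomorphic.
\end{lemma}
\begin{proof}
Given $p>4$, the map $v\mapsto\cC(\alpha1_Dv)$ is a contraction on both $L^4$ and $L^p$ if the disc $D$ is small. For $\chi\in C_0^\infty(D)$ we have $\chi c=\cC(\alpha\chi c)+\cC(c\pb\chi)$, so $\chi c\in L^p$. The stated regularity follows from the equation.

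On a small disc $D$, solve $F_D=I+\cC(\alpha1_DF_D)$ and $\tilde F_D=I-\cC(\tilde F_D\alpha1_D)$ in $I+L^4(\C)$. The product $\tilde F_DF_D$ is entire and tends to $I$, so it equals $I$. The transition matrices $F_D^{-1}F_{D'}$ are holomorphic. Holomorphic vector bundles on $\C$ are trivial~\cite[\S30]{For}, so the $F_D$ can be modified to form a global $F$. The last assertion follows from the product rule.
\end{proof}

We call $F$ a \emph{frame}. We have no useful bound for its size. The next estimate, in contrast, is linear in $|\alpha|^2$.

\begin{lemma}\label{band}
Let $\alpha\in L^2(\C;\C^{d\times d})$ have compact support. Suppose that $G\in L^4_{\rm loc}$ solves $\pb G=\alpha G$, is constant outside a compact set, and has first component $1$. Put $t=|G|^2$. Then for $M\geq1$,
\[\frac1M\int_{M\le t\le2M}|\na G|^2\le C\int_{t\geq M/2}|\alpha|^2,\]
with $C$ independent of $\alpha$, $G$ and $M$.
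\end{lemma}
\begin{proof}
Split a vector $v$ into parts $v^\parallel$ and $v^\perp$, parallel and orthogonal to $G$. For a function $\chi(t)$ put
\[H_\chi(G;v)=t^{-1}\chi(t)|v^\perp|^2+\chi'(t)|v^\parallel|^2.\]
For smooth $G$, a direct calculation gives
\begin{equation}\label{exact}
d\big(t^{-1}\chi(t)\,\bar G\cdot dG\big)=\big(H_\chi(G;\partial G)-H_\chi(G;\pb G)\big)\,d\bar z\wedge dz.
\end{equation}
Take $\chi(t)=\chi_0(t/M)$, where $\chi_0$ is smooth and nondecreasing, vanishes on $[0,1/2]$, has positive derivative on $[1,2]$, and is eventually constant. Then $0\le H_\chi(G;v)\le Ct^{-1}|v|^21_{t\geq M/2}$, and $H_\chi(G;v)\geq cM^{-1}|v|^2$ where $M\le t\le2M$. So it suffices to prove that
\begin{equation}\label{Hineq}
\int H_\chi(G;\partial G)\le\int H_\chi(G;\pb G).
\end{equation}

We may assume that the first row of $\alpha$ vanishes. Write $\alpha G=\alpha^\flat G+f$, where $\n{\alpha^\flat}_2$ is small and $\alpha-\alpha^\flat$ is bounded, so that $f\in L^2$. Approximate $\alpha^\flat$ and $f$ in $L^2$ by smooth $\alpha_j$ and $f_j$, with vanishing first row and supports in a fixed disc. Let $G_\infty$ be the value of $G$ at infinity, and solve
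\[G_j=G_\infty+\cC(\alpha_jG_j+f_j)\]
by contraction in $G_\infty+L^4$. The $G_j$ are smooth, have first component $1$, and satisfy $\na G_j=O(|z|^{-2})$. By~\eqref{exact}, they satisfy~\eqref{Hineq} with equality.

Now $G_j-G\to0$ in $L^4$ and $\na G_j\to\na G$ in $L^{4/3}$. The functions $H_\chi(G_j;\pb G_j)$ are bounded by $C(|\alpha_j|^2+|f_j|^2)$, so they converge in $L^1$. Fatou's lemma gives~\eqref{Hineq}.
\end{proof}

For $k\neq0$, give the $(n-2)$-sphere $S_k=\{\z\in\cN:\Re\z=k\}$ its normalized measure. An \emph{amplitude} is a measurable function $c(x,\z)$ on $\R^n\times S_k$ with two properties. It is an $L^4_{\rm loc}$ solution of~\eqref{te} on almost every $\z$-plane $P$, for almost every $\z$, and the quantity
\[(1+\n a_{L^2(P)})\n c_{L^4(P\cap4B)}\]
is essentially bounded in $(\z,P)$.

By the Jankov--von Neumann selection theorem~\cite[\S18]{Kec}, frames can be chosen measurably in $(\z,P)$. Any measurable family of solutions becomes an amplitude if it is set equal to zero on the planes where the above quantity exceeds some $M$. We call this \emph{truncation}. Almost every plane survives once $M$ is large enough.

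\begin{lemma}\label{approx}
For every amplitude $c$ there are measurable $c_j(x,\z)$, smooth in $x\in\overline B$ with each $x$-derivative bounded, such that
\[\int_{S_k}\int_B\Big((1+a)|c_j-c|^2+\frac{|2\z\cdot\na_Ac_j-Wc_j|^2}{1+a}\Big)\,dx\,d\z\to0.\]
If $\cL$ is linked and $c''=Jc'$ outside $B_0$, we can arrange that $c_j''=Jc_j'$ outside $B_1$.
\end{lemma}
\begin{proof}
On each plane let $f_j=\alpha c\,1_{|\alpha c|>j}$ and $c_j=c-\cC f_j$. The norms $\n{f_j}_{L^{4/3}(P)}$ are uniformly bounded and tend to zero. Hence $c_j\to c$ in $L^4(2B\times S_k)$. Also
\[|\pb c_j-\alpha c_j|\le Ca\big(|c|1_{|\alpha c|>j}+|c-c_j|\big).\]
Since $\int a|v|^2\le\n a_2\n v_4^2$, the asserted convergence holds for these $c_j$.

For fixed $j$, the function $\pb c_j=\alpha c-f_j$ is bounded, and therefore $c_j$ is bounded on $2B\times S_k$. If we mollify in all the $x$ variables, then $c_j$ and $\z\cdot\na c_j$ are approximated boundedly almost everywhere. So we may take $c_j$ smooth. In the linked case, replace $c_j''$ by $\chi c_j''+(1-\chi)Jc_j'$, where $\chi\in C_0^\infty(B_1)$ equals $1$ on $B_0$.
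\end{proof}

\section{Inequalities up to finite rank}\label{rank}
An inequality for the elements of a vector space holds \emph{up to rank $D$} if it holds on a subspace of codimension at most $D$. When inequalities are combined their ranks add. Substituting a linear function of another vector does not increase the rank. For a Hilbert--Schmidt operator $R$, we have $\n{Ru}\le\delta\n u$ up to rank $\delta^{-2}\n R_{HS}^2$.

We need a form of the Cwikel--Lieb--Rozenblum inequality. The argument is due to Rumin~\cite{Rum}; see also~\cite{Fra}.

\begin{lemma}\label{clr}
Let $T$ be a positive self-adjoint operator on a closed subspace of $L^2(\R^n;\C^d)$, and let $p>1$. Suppose that
\[\n{T^{-1/2}1_{(0,E]}(T)}_{L^2\to L^\infty}^2\le\Gamma E^{p-1}\qquad\text{for all }E>0.\]
If $0\le V\in L^p$, then $\int V|u|^2\le\n{T^{1/2}u}_2^2$ up to rank $C_{p,d}\Gamma\int V^p$.
\end{lemma}
\begin{proof}
It suffices to bound the dimension $D$ of a subspace on which the reverse inequality holds. Choose a basis $u_j$ with $T^{1/2}u_j$ orthonormal, and put $\rho=\sum|u_j|^2$. By Bessel's inequality, $\sum|1_{(0,E]}(T)u_j|^2\le d\,\Gamma E^{p-1}$ almost everywhere. Therefore
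\begin{align*}
D&=\int_0^\infty\sum_j\n{1_{(E,\infty)}(T)u_j}_2^2\,dE\\
&\geq\iint\big(\sqrt\rho-\sqrt{d\,\Gamma E^{p-1}}\big)_+^2\,dE\,dx=c\,\Gamma^{-1/(p-1)}\int\rho^{p'}.
\end{align*}
Combine this with $D\le\int V\rho\le\n V_p\n\rho_{p'}$.
\end{proof}

Lemma~\ref{basic} gives $\n{1_{[0,E]}(H)}^2_{L^2\to L^\infty}\le CE^{n/2}$. Summing dyadically, we see that Lemma~\ref{clr} applies to $H$ with $p=n/2$. Thus, for $u\in H^1_A(\R^n)$,
\begin{equation}\label{magclr}
\int V|u|^2\le\n{\na_Au}_2^2\quad\text{up to rank }C\int V^{n/2}.
\end{equation}

Next we define our norms. For $\tau\geq1$, let $a_\tau^2$ be the convolution of $a^2$ with the probability density $c_n\tau^ne^{-\tau|x|}$, and put
\[b=1+\min(a_\tau,\tau).\]
Then $1\le b\le2\tau$ and $|\na b|\le\tau b$. In particular $b$ is constant up to a bounded factor on sets of diameter $C/\tau$. As $\tau\to\infty$, both $a_\tau$ and $b-1$ tend to $a$ in $L^2$. Consequently
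\begin{equation}\label{ui}
\lim_{\tau\to\infty}\int_{a_\tau>\tau}a_\tau^2=0,\qquad\lim_{M\to\infty}\limsup_{\tau\to\infty}\int_{b>M}b^2=0.
\end{equation}
We give $H^1_A(\R^n)$ the norm
\[\tn v^2=\int b\,(|v|^2+\tau^{-2}|\na_Av|^2)\,dx,\]
and write $\tn\cdot_*$ for the dual norm. The notation $\tn v_U$ means that the integral is taken over $U$.

\section{The Carleman estimate}\label{carleman}
Fix a unit vector $k$, put $x_1=k\cdot x$, and let $\cL_\sigma=e^{-\sigma x_1}\cL e^{\sigma x_1}$ for $\tau\le\sigma\le2\tau$. The arguments of this section remain valid if $a$ is replaced by any larger function in $L^2$.

\begin{proposition}\label{carl}
Let $\cL$ be admissible and let $\e>0$. There is $C_\e$ such that, for all large $\tau$, the inequality
\[\tau\tn v\le C_\e\tn{\cL_\tau v}_*,\qquad v\in H^1_{A,0}(B),\]
holds up to rank $\e\tau^{n-2}$.
\end{proposition}

We first reduce to frequencies of size $O(\tau)$. Let $P_0$ be convolution with a smooth, even, nonnegative mollifier supported in the ball of radius $\ell=1/(K\tau)$, and let $P=P_0^2$.

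\begin{lemma}\label{low}
If $K$ is a sufficiently large constant, then up to rank $o(\tau^{n-2})$,
\[\tn v\le C\n{b^{1/2}Pv}_2+C\tau^{-1}\tn{\cL_\sigma v}_*.\]
\end{lemma}
\begin{proof}
We have $|q|+\tau|W|\le2\tau^2+V$, where $V=|q|1_{|q|>\tau^2}+\tau|W|1_{|W|>\tau}$. Moreover $\int V^{n/2}=o(\tau^{n-2})$. For $n\geq4$ this follows from $n/2\le n-2$. For $n=3$ it follows from $(\tau|W|)^{3/2}\le\tau|W|^2$ on $\{|W|>\tau\}$.

Now pair $\cL_\sigma v$ with $bv$. Since $\tn{bv}\le C\tau\tn v$, we get
\[\frac12\int b|\na_Av|^2\le C\tau^2\int b|v|^2+\int Vb|v|^2+C\tau\tn{\cL_\sigma v}_*\tn v.\]
We absorb the term with $V$ by applying~\eqref{magclr}, with potential $8V$, to $b^{1/2}v$. Thus, up to rank $o(\tau^{n-2})$,
\[\tn v\le C\n{b^{1/2}v}_2+C\tau^{-1}\tn{\cL_\sigma v}_*.\]
It remains to prove that, up to rank $o(\tau^{n-2})$ and with $C$ independent of $K$,
\begin{equation}\label{poinc}
\n{b^{1/2}(v-Pv)}_2\le CK^{-2/(n+2)}\tn v.
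\end{equation}

Tile $\R^n$ by cubes $Q$ of side $\ell$, and let $N_Q^2=\fint_{5Q}(|v|^2+\tau^{-2}|\na_Av|^2)$. Suppose first that $\fint_{5Q}a^2\le\tau^2$. Since $|\na v|\le|\na_Av|+a|v|$, the $L^1$ Poincar\'e inequality gives
\[\fint_Q|v-Pv|\le C\ell\fint_{5Q}|\na v|\le CK^{-1}N_Q.\]
The Sobolev inequality for $|v|$ bounds the $L^{2n/(n-2)}$ average of $v-Pv$ over $Q$ by $CN_Q$. By H\"older's inequality, the $L^2$ average is at most $CK^{-2/(n+2)}N_Q$. These cubes therefore contribute an acceptable amount to~\eqref{poinc}.

Let $S$ be the union of $5Q$ over the remaining cubes. Then
\[|S|\le C\tau^{-2}\int_{a>\tau/2}a^2=o(\tau^{-2}).\]
Apply~\eqref{magclr} with potential $K^2\tau^21_S$ to $b^{1/2}v$. It gives $\n{b^{1/2}v}_{L^2(S)}\le CK^{-1}\tn v$ up to rank $o(\tau^{n-2})$, and~\eqref{poinc} follows.
\end{proof}

From now on $K$ is fixed. Given $s\in\R$ and $h>0$, let $\Sigma_r=\{|x_1-s|\le rh\}$.

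\begin{lemma}\label{slab}
There are constants $C$ and $\delta>0$ with the following property. Let $M\geq2$ and $h=\delta^2/M$. For large $\tau$, the functions $v\in H^1_{A,0}(B)$ supported in $\Sigma_2$ satisfy $\tau\tn v\le C\tn{\cL_\sigma v}_*$ up to rank
\begin{equation}\label{slabrank}
C\tau^{n-2}\int_{\Sigma_4\cap\{b>M\}}b^2+o(\tau^{n-2}).
\end{equation}
\end{lemma}
\begin{proof}
Inequalities in this proof hold up to a rank of the form~\eqref{slabrank}, where the constant in the rank may depend on $\delta$. The constants $C$ in the inequalities themselves are independent of $\delta$, $M$ and $\tau$. Let
\[p(\xi)=|\xi|^2-\sigma^2-2i\sigma\xi_1,\qquad T=\tau^{-1}|p(D)|+h^{-1}.\]
Thus $p(D)$ is the conjugate of $-\Delta$, and $\n{T^{1/2}\phi}_2$ is a Bourgain-type norm of the kind used in~\cite{HT,Hab}. We claim that
\begin{equation}\label{weight}
\n{b^{1/2}\phi}_{L^2(\Sigma_4)}\le C\delta\n{T^{1/2}\phi}_2.
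\end{equation}
For the frequencies where $T>\tau/\delta^2$, this follows from $b\le2\tau$. On the set $\{b\le M\}$ it follows from $T\geq h^{-1}$. For $E\le\tau/\delta^2$, the set $\{T(\xi)\le E\}$ is contained in $\{|\xi_1|\le E,\ ||\xi|^2-\sigma^2|\le\tau E\}$, which has measure at most $C_\delta\tau^{n-2}E^2$. Hence $\int_{T\le E}T^{-1}d\xi\le C_\delta\tau^{n-2}E$. The rest of~\eqref{weight} follows from Lemma~\ref{clr} with exponent $2$, applied to functions with spectrum in $\{T\le\tau/\delta^2\}$ and to $V=\delta^{-2}b1_{\Sigma_4\cap\{b>M\}}$.

Next put
\[Y(\phi)^2=\int_{\Sigma_3}(b+a^2/b)\big(|P\phi|^2+\tau^{-2}|\na P\phi|^2\big)\,dx.\]
The last factor is bounded by a constant times the average of $|P_0\phi|^2$ over a ball of radius $\ell$. The average of $a^2$ over such a ball is at most $Ca_\tau^2$. Since $a_\tau\le b$ where $a_\tau\le\tau$, we obtain
\[Y(\phi)^2\le C\int_{\Sigma_4}b|\phi|^2+C\tau^{-1}\int_{a_\tau>\tau}a_\tau^2|P_0\phi|^2.\]
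The function $1/|p|$ is locally integrable, so by scaling the symbol of $P_0T^{-1/2}$ has squared $L^2$ norm $O(\tau^{n-1})$. By~\eqref{ui}, the operator $\tau^{-1/2}a_\tau1_{a_\tau>\tau}P_0T^{-1/2}$ has squared Hilbert--Schmidt norm $o(\tau^{n-2})$. With~\eqref{weight}, this gives
\begin{equation}\label{Y}
Y(\phi)\le C\delta\n{T^{1/2}\phi}_2.
\end{equation}

For smooth $\psi$, the difference $\langle\cL_\sigma v,\psi\rangle-\langle p(D)v,\psi\rangle$ equals
\[\int\big((\na_A+\sigma k)v\cdot\overline{iA\psi}+iAv\cdot\overline{(\na-\sigma k)\psi}+(q+\tau W)v\cdot\bar\psi\big)\,dx.\]
Take $\psi=P\phi$, and in each term group one factor of $a$ with $\psi$. The Sobolev inequality gives $\n{|bq|^{1/2}v}_2\le C\tau\tn v$, so the integral is at most $C\tau\tn vY(\phi)$ in absolute value. If $\chi(x_1)$ equals $1$ near $\Sigma_2$ and is supported in $\Sigma_3$, then $\tn{\chi P\phi}\le CY(\phi)$ for large $\tau$, because $b\le2\tau$. Hence
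\[|\langle p(D)Pv,\phi\rangle|\le C(\tau\tn v+\tn{\cL_\sigma v}_*)Y(\phi).\]
We choose $\phi=T^{-1}p(D)Pv$, which is linear in $v$. By~\eqref{Y},
\begin{equation}\label{pv}
\n{T^{-1/2}p(D)Pv}_2\le C\delta(\tau\tn v+\tn{\cL_\sigma v}_*).
\end{equation}

Since $Pv$ is supported in $\Sigma_3$, the Cauchy--Schwarz inequality in $x_1$ shows that at most half of $\int|\widehat{Pv}|^2$ comes from the set $|\xi_1|<1/(4h)$. This set contains $\{|p|<\tau/(2h)\}$, where $T\le2/h$. Everywhere else $T\le3|p|/\tau$. Therefore
\[\n{T^{1/2}Pv}_2\le C\tau^{-1}\n{T^{-1/2}p(D)Pv}_2.\]
Combining this with Lemma~\ref{low}, with~\eqref{weight} for $\phi=Pv$, and with~\eqref{pv}, we obtain
\[\tn v\le C\delta^2\tn v+C\tau^{-1}\tn{\cL_\sigma v}_*.\]
Now fix $\delta$ small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{carl}]
Let $M$ be large and let $h=\delta^2/M$. After translating $x_1$, cover $B$ by the slabs $I_j=\{jh\le x_1\le(j+1)h\}$, $1\le j\le j_*$. Put $N_j=\tn v_{I_j}$, so that $N_0=0$. Let $\chi_j(x_1)$ equal $1$ on $I_j\cup I_{j+1}$ and be supported in $I_{j-1}\cup\dots\cup I_{j+2}$.

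Apply Lemma~\ref{slab}, with $\sigma=\tau+\mu_j$, to $e^{-\mu_j(x_1-(j+1)h)}\chi_jv$. The exponential is at least $1$ on $I_j$ and at most $e^{-\mu_jh}$ on $I_{j+2}$. The commutator $[\cL_\tau,\chi_j]v$ is supported in $I_{j-1}\cup I_{j+2}$ and is bounded pointwise by $C_h(\tau|v|+|\na_Av|)$. For large $\tau$ we conclude that
\[N_j\le C_{h,\mu_j}\big(\tau^{-1}\tn{\cL_\tau v}_*+N_{j-1}\big)+C_he^{-\mu_jh}\tn v.\]
Choose $\mu_{j_*},\mu_{j_*-1},\dots,\mu_1$ in this order, independently of $\tau$, each sufficiently large in terms of those already chosen. Iterating the last inequality then gives
\[\tn v\le\sum_jN_j\le C_M\tau^{-1}\tn{\cL_\tau v}_*+\tfrac12\tn v.\]
We used Lemma~\ref{slab} once for each $j$, on slabs of bounded overlap. So the total rank is at most $C\tau^{n-2}\int_{b>M}b^2+o(\tau^{n-2})$, with $C$ independent of $M$. By~\eqref{ui}, this is less than $\e\tau^{n-2}$ if first $M$ and then $\tau$ are large.
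\end{proof}

\section{Complex geometrical optics solutions}\label{cgo}
\begin{proposition}\label{cgoprop}
Let $\cL$ be admissible, let $k\neq0$, and let $c$ be an amplitude. As $\tau\to\infty$,
\[\int_{S_k}\inf_u\n{e^{-\tau\z\cdot x}u-c(\cdot,\z)}_{L^2(B)}^2\,d\z\to0,\]
where $u$ ranges over the solutions of $\cL u=0$. If $\cL$ is linked and $c''=Jc'$ outside $B_0$, then the same is true with $u$ restricted by the condition $u''=Ju'$ outside $B_1$.
\end{proposition}
\begin{proof}
Replacing $(\tau,W)$ by $(\tau|k|,W/|k|)$, we may assume that $|k|=1$. Let $X$ be the space $H^1_A(B)$ with the norm $\tn\cdot_B$. In the linked case, let $X$ be instead the subspace on which $v''=Jv'$ outside $B_1$. Let $\cT$ be $\cL_\tau$, regarded as a map from $X$ to the dual of $(H^1_{A,0}(B),\tn\cdot)$. We claim that
\begin{equation}\label{distker}
\dist(v,\ker\cT)\le C_\e\tau^{-1}\n{\cT v}\quad\text{up to rank }2\e\tau^{n-2}.
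\end{equation}

Apply Proposition~\ref{carl} to $\cL^*$ and $-k$, and let $Y\subset H^1_{A,0}(B)$ be the subspace on which the estimate holds. By duality, to each functional $f$ we can assign linearly a function $r$ with $\tn r\le C_\e\tau^{-1}\n f$, such that $\cL_\tau r-f$ annihilates $Y$. The annihilator has dimension at most $\e\tau^{n-2}$, so $\cL_\tau r=f$ in $B$ up to that rank. Taking $f=\cT v$ proves~\eqref{distker} when there is no constraint.

In the linked case, apply this construction to the first equation only, keeping the weight $b$. We get $r'$ such that $e^{\tau x_1}(v'-r')$ solves that equation. Since $\cL$ is linked, $v'-r'$ is the first component of some $v_0\in\ker\cT$, which we may choose linearly in $v$. The difference $r=v-v_0$ satisfies $\cT r=\cT v$ and equals $(r',Jr')$ outside $B_1$. If $\chi\in C_0^\infty(B)$ equals $1$ near $\overline{B_1}$, then
\[\tn{\cL_\tau(\chi r)}_*\le C\n{\cT v}+C\tau\tn{r'}.\]
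Proposition~\ref{carl} now bounds $\chi r$, and~\eqref{distker} follows.

Let $\Pi$ be the spectral projection of $|\cT|$ for the interval $(0,\tau/(2C_\e))$. By~\eqref{distker}, its rank is at most $2\e\tau^{n-2}$. For every $f\in X$,
\begin{equation}\label{spec}
\dist(f,\ker\cT)\le\tn{\Pi f}_B+2C_\e\tau^{-1}\n{\cT f}.
\end{equation}
We apply this to $f_j=e^{i\tau\eta\cdot x}c_j$, where $\z=k+i\eta$ and $c_j$ is given by Lemma~\ref{approx}.

\emph{The second term of~\eqref{spec}.} Let $\phi\in H^1_{A,0}(B)$ satisfy $\tn\phi\le1$, and put $\psi=e^{-i\tau\eta\cdot x}\phi$. Then $\n\psi_2\le1$ and $\n{\na_A\psi}_2\le C\tau$. For any vector field $Z\in C_0^\infty(B)$ and any bounded $q^\sharp$, integration by parts and the Sobolev inequality give
\[|\langle L_{A,q}c_j,\psi\rangle|\le C\tau\n{\na_Ac_j-Z}_{L^2(B)}+C_j\tau\n{|q|1_{q\ne q^\sharp}}_1^{1/2}+\n{\na_A^*Z}_2+C_j\n{q^\sharp}_\infty.\]
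Taking $Z$ close to $\na_Ac_j$ and $q^\sharp$ a truncation of $q$, we see that this is $o(\tau)$ uniformly in $\phi$, for fixed $j$ and $\z$. It is also $O(\tau)$ uniformly in $\z$. By~\eqref{conj} and dominated convergence,
\[\limsup_{\tau\to\infty}\int_{S_k}\tau^{-2}\n{\cT f_j}^2\,d\z\le\int_{S_k}\int_B\frac{|2\z\cdot\na_Ac_j-Wc_j|^2}{1+a}\,dx\,d\z,\]
which tends to zero as $j\to\infty$.

\emph{The first term of~\eqref{spec}.} The map $v\mapsto b^{1/2}(v,\tau^{-1}\na_Av)$ embeds $X$ isometrically in $L^2(B)$, so we may regard $\Pi$ as a projection there. Let $\Gamma=(1+a)^{1/2}(c,i\eta c)$. The image of $f_j$ differs from $e^{i\tau\eta\cdot x}\Gamma$ by a function that tends to zero in $L^2(B\times S_k)$, as first $\tau$ and then $j$ tend to infinity.

We claim that for every fixed $\Gamma\in L^2(B\times S_k)$,
\[\lim_{\e\to0}\limsup_{\tau\to\infty}\int_{S_k}\n{\Pi(e^{i\tau\eta\cdot x}\Gamma)}_2^2\,d\z=0.\]
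By density, it suffices to consider products of a bounded function of $x$ and a bounded function of $\z$. For these, sum over an orthonormal basis of the range of $\Pi$, using
\[\int_{S_k}|\hat\psi(\tau\eta)|^2\,d\z\le C\tau^{-(n-2)}\n\psi_2^2,\qquad\psi\in L^2(B).\]
This inequality holds because $|\hat\psi|^2$ is bounded by its convolution with a fixed rapidly decreasing function.

Now let $\tau\to\infty$, then $j\to\infty$, and then $\e\to0$ in~\eqref{spec}. Since $b\geq1$ and $c_j\to c$ in $L^2$, the proposition follows.
\end{proof}

\begin{proposition}\label{gexists}
Let $\cL$ be linked. For every $k\ne0$, almost every $\z\in S_k$ and almost every $\z$-plane, there is a unique $L^4_{\rm loc}$ matrix function $g$ on that plane such that
\begin{equation}\label{geq}
2\z\cdot(\na g+iA''g-igA')=w,\qquad g=J\text{ outside }B_0.
\end{equation}
\end{proposition}
\begin{proof}
Let $c'$ be an amplitude for $L_{A',q'}$ at $\z$, and let $\tilde c$ be an amplitude for $\cL^*$ at $-\bar\z$. By Proposition~\ref{cgoprop} there are solutions $u'=e^{\tau\z\cdot x}v'$ and $\tilde u=e^{-\tau\bar\z\cdot x}\tilde v$ such that $v'\to c'$ and $\tilde v\to\tilde c$ in $L^2(B)$. This holds for almost every $\z$ along a sequence $\tau\to\infty$. Extend $u'$ to a solution $u$ equal to $(u',Ju')$ outside $B_0$. If $\chi\in C_0^\infty(B)$ equals $1$ near $\overline{B_0}$, then
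\[0=\langle\cL u,\chi\tilde u\rangle-\langle\chi u,\cL^*\tilde u\rangle=\int\na\chi\cdot(\na u\cdot\bar{\tilde u}-u\cdot\na\bar{\tilde u})\,dx.\]
Near the support of $\na\chi$ both solutions are harmonic. There $\tau^{-1}\na v'$ and $\tau^{-1}\na\tilde v$ are bounded in $L^2$ by Caccioppoli's inequality, and they tend weakly to zero. Dividing by $\tau$, we obtain
\begin{equation}\label{moments}
\int(\z\cdot\na\chi)\,(c',Jc')\cdot\bar{\tilde c}\,dx=0.
\end{equation}
We may multiply $c'$ by $e^{i\theta\cdot x^\perp}$, where $\theta\in\mathbb Q^n$ and $x^\perp$ is the component of $x$ normal to the $\z$-planes. Hence~\eqref{moments} holds on almost every $\z$-plane separately.

Let $F'$ be a frame for the first equation and $F$ a frame for the whole system. The columns of $\bar z^j(F^{-1})^*$, $j\geq0$, solve the transport equation for $\cL^*$ at $-\bar\z$. Use their truncations for $\tilde c$, and truncations of the columns of $F'$ for $c'$. On almost every plane $P$, the function $f=F^{-1}(F',JF')$ then satisfies $\int z^jf\,\pb\chi=0$ for all $j\geq0$. It is holomorphic outside the disc $P\cap\overline{B_0}$, and these identities say that its Laurent series has no negative powers. Thus $(F',JF')$ agrees outside the disc with a solution $(C',C'')$ of~\eqref{te} on all of $P$.

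By Lemma~\ref{frame}, a compactly supported solution of a homogeneous equation $\pb c=\alpha c$ vanishes. Hence $C'=F'$, and $g=C''(F')^{-1}$ solves~\eqref{geq}. The same fact gives uniqueness.
\end{proof}

By uniqueness and measurable selection, these solutions define a measurable function $g(x,\z)$ almost everywhere on $\R^n\times\cN$. Under complex scaling of $\z$, it is homogeneous of degree $0$ if $J=I$ and of degree $-1$ if $J=0$. Truncations of the columns of $(F',gF')$ are amplitudes to which the second part of Proposition~\ref{cgoprop} applies. At almost every point these columns span the graph of $g$.

\section{Planes and spheres}\label{spheres}
From now on $\cL$ is linked, and $B_0$, $B_1$, $B$ are centered at the origin with radii $1/2$, $1$, $12$. For small $\beta\in\R^n$ consider the M\"obius map
\[\phi_\beta(x)=\lambda(x)(x+|x|^2\beta),\qquad\lambda(x)=(1+2\beta\cdot x+|\beta|^2|x|^2)^{-1}.\]
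It maps our three balls to balls, its conformal factor is $\lambda$, and $\lambda^{(n-2)/2}$ is harmonic. Define new coefficients by $\phi_\beta^*\tilde A=A$ as one-forms, $\tilde q\circ\phi_\beta=\lambda^{-2}q$ and $\tilde W\circ\phi_\beta=\lambda^{-2}W$. Then the Kelvin transform $u=\lambda^{(n-2)/2}\tilde u\circ\phi_\beta$ identifies the solutions of $\tilde\cL\tilde u=0$ with those of $\cL u=0$.

In particular $\tilde\cL$ is linked. Let $\tilde g(y,\xi)$ be the function that Proposition~\ref{gexists} associates with it, and put
\[g_\beta(x,\z)=\tilde g(\phi_\beta(x),\xi),\qquad\z=D\phi_\beta(x)^t\xi.\]
For fixed $\xi$, this solves~\eqref{geq} with $\z$ depending on $x$, along the preimages of the $\xi$-planes. These preimages are spheres or planes. The one through $x$ is tangent to the $\z$-plane through $x$.

\begin{proposition}\label{tangent}
For every sufficiently small $\beta$, we have $g_\beta=g$ almost everywhere in $B\times\cN$.
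\end{proposition}

For a center $x_*$ with $|x_*|<2$, let $\cS\subset L^2(B;\C^{2m})$ be the closure of the space of functions $e^{-\tau|x-x_*|^2/2}u$, where $\cL u=0$ and $u''=Ju'$ outside $B_1$. Let $B_*=B(x_*,8)$, and put
\[D_\tau=\frac{2(64\tau)^{n-1}}{(n-1)!}.\]
The space of spherical harmonics of degree $l$ has dimension
\[d_l=\frac{(2l+n-2)(l+n-3)!}{(n-2)!\,l!},\]
so $D_\tau$ is asymptotic to $\sum_{l\le64\tau}d_l$. The point of the next lemma is the factor $m$, where two unrelated equations would give $2m$.

\begin{lemma}\label{count}
There is an orthogonal projection $\Pi$ of rank at most $(m+o(1))D_\tau$, uniformly in $x_*$, such that
\[\n{f-\Pi f}_2^2\le2\n f_{L^2(B\setminus B_*)}^2\qquad\text{for all }f\in\cS.\]
\end{lemma}
\begin{proof}
Let $R=8+\tau^{-1/3}$ and $N=\tau R^2$, and write $\n u_\rho$ for the $L^2$ norm on the sphere $|x-x_*|=\rho$. Let $f=e^{-\tau|x-x_*|^2/2}u$ be as in the definition of $\cS$. Require that $u'$ have no spherical harmonics of degree at most $N$ on the sphere of radius $R$. This is $(m+o(1))D_\tau$ conditions, and they imply the same property for $u''$.

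Let $u^+$ be the harmonic extension of $u$ to the inside of that sphere. Then $\n{u^+}_\rho\le(\rho/R)^N\n u_R$. Since $\log(\rho/R)\le\rho/R-1$,
\[e^{-\tau\rho^2/2}\n{u^+}_\rho\le e^{-\tau(R-\rho)^2/2}e^{-\tau R^2/2}\n u_R.\]
Let $\chi\in C_0^\infty(B_1)$ equal $1$ on $B_0$. The function $v=u-(1-\chi)u^+$ belongs to $H^1_{A,0}(B(x_*,R))$ and satisfies $\cL v=-[\Delta,\chi]u^+$. By~\eqref{magclr}, we have $\Re\langle\cL v,v\rangle\geq\frac12\n{\na_Av}_{L^2}^2$ up to rank $C\tau^{n/2}=o(D_\tau)$. Since $B_1\subset B(x_*,3)$, it follows that
\[\n v_{L^2}\le C\n{u^+}_{L^2(B(x_*,4))}\le C2^{-N}\n u_R.\]
Finally, the mean value property on balls of radius $1/\tau$ gives
\[e^{-\tau R^2/2}\n u_R\le C\tau^{1/2}\n f_{L^2}.\]
As $\sqrt e<2$, these three estimates show that $\n f_{L^2(B_*)}=o(1)\n f_{L^2}$ up to rank $(m+o(1))D_\tau$.

Let $T$ be the compression to $\cS$ of multiplication by $1_{B_*}$, and let $\Pi$ be its spectral projection for $(1/2,1]$. We have just proved the bound on the rank of $\Pi$, and $1-\Pi\le2(1-T)$ on $\cS$.
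\end{proof}

\begin{proof}[Proof of Proposition~\ref{tangent}]
Let $|x_*|<2$, let $\z\in\cN$ satisfy $|\Re\z|<8$, and put $x_0=x_*+\Re\z\in B_*$. Define $\xi$ by $\z=D\phi_\beta(x_0)^t\xi$. Let $e_\beta$ be the function
\[\exp\big(\tau\xi\cdot\phi_\beta(x)-\tau|x-x_*|^2/2\big),\]
normalized in $L^2(B)$. On $B$ we have
\[\xi\cdot(\phi_\beta(x)-\phi_\beta(x_0))=\z\cdot(x-x_0)+O(|\beta||x-x_0|^2).\]
Rescaling by $\tau^{1/2}$ about $x_0$, we find that for small $\beta$ and large $\tau$, uniformly in $x_*$ and $\z$,
\begin{equation}\label{overlap}
|e_\beta(x)|^2\le C\tau^{n/2}e^{-\tau|x-x_0|^2/2},\qquad|\langle e_\beta,e_0\rangle|\geq\tfrac12.
\end{equation}
Let $E_\beta\subset\C^{2m}$ be the graph of $g_\beta(x_0,\z)$, a subspace of dimension $m$. Put
\[\delta_\beta(x_*,\z)=\sup_{y\in E_\beta,\,|y|=1}\dist(e_\beta y,\cS)+\n{e_\beta}_{L^2(B\setminus B_*)}.\]
This function is bounded and measurable. By Lemma~\ref{count},
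\begin{equation}\label{inrange}
\n{(1-\Pi)e_\beta y}_2\le3\delta_\beta\qquad\text{for unit vectors }y\in E_\beta.
\end{equation}

\emph{The errors $\delta_\beta$ tend to zero in measure as $\tau\to\infty$.} For the second term this is clear from~\eqref{overlap}. For the first, use $(x_0,\xi)$ as variables and fix $\Re\xi$. Apply Proposition~\ref{cgoprop} to $\tilde\cL$ and to the truncated columns described at the end of Section~\ref{cgo}. We obtain $m$ solutions of the form $u=e^{\tau\xi\cdot\phi_\beta}(c+r)$, with $u''=Ju'$ outside $B_1$ and with $\n r_{L^2(B)}\to0$ in mean square over $\xi$. The $m$ vectors $c(x_0,\xi)$ do not depend on $\tau$. They form a basis of $E_\beta$ outside a set whose measure can be made arbitrarily small by raising the truncation level. By~\eqref{overlap},
\[\dist(e_\beta c(x_0),\cS)^2\le C\tau^{n/2}\int_Be^{-\tau|x-x_0|^2/2}|c(x)-c(x_0)+r(x)|^2\,dx.\]
The integral of the right side over $x_0$ and $\xi$ tends to zero, by continuity of translation in $L^2$. This proves the assertion, for $\beta=0$ as well.

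\emph{The solutions with linear phase exhaust the rank of $\Pi$.} We regard $\Pi$ as a projection in $L^2(\R^n;\C^{2m})$. Write $\z=\kappa U(1,i,0,\dots,0)$ with $U\in O(n)$, and let $s=\tau\kappa^2$. Up to a constant phase and an exponentially small error, $e_0$ is the coherent state
\[\psi_\z=\sum_{l\geq0}\Big(\frac{e^{-s}s^l}{l!}\Big)^{1/2}h_l,\qquad h_l=\Big(\frac\tau\pi\Big)^{n/4}\frac{(\sqrt\tau z)^l}{\sqrt{l!}}e^{-\tau|x-x_*|^2/2},\]
where $z=\z\cdot(x-x_*)/\kappa$. Each $h_l$ is a unit vector in $L^2(\R^n)$. Let $P_l$ be the projection onto the products of the Gaussian with harmonic polynomials homogeneous of degree $l$ about $x_*$. The ranges of the $P_l$ are inequivalent irreducible representations of $O(n)$. Let $d\mu=2s^{n-2}\,ds\,dU/(n-2)!$, where $dU$ is normalized Haar measure. Schur's lemma gives
\[\int\langle\,\cdot\,,\psi_\z\rangle\psi_\z\,d\mu=\sum_l\frac{2(l+n-2)!}{(n-2)!\,l!\,d_l}P_l=\sum_l\Big(1+\frac{n-2}{2l+n-2}\Big)P_l.\]
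The coefficients are bounded and tend to $1$. So the trace of the product of this operator with $\Pi$ is at most $(m+o(1))D_\tau$. Also $\mu(\kappa<8)=D_\tau$, and the probability measure $\nu=D_\tau^{-1}1_{\kappa<8}\,\mu$ on $\cN$ does not depend on $\tau$. We conclude that
\begin{equation}\label{trace}
\int\sum_{j=1}^{2m}\n{\Pi e_0y_j}_2^2\,d\nu\le m+o(1).
\end{equation}
Here $y_j$ is an orthonormal basis of $\C^{2m}$, and the sum does not depend on its choice.

For each $\z$, take the first $m$ basis vectors in $E_0$. By~\eqref{inrange}, they contribute at least $m(1-9\delta_0^2)$. Let $\gamma$ be the supremum of $\n{\Pi e_0y'}_2$ over unit vectors $y'\perp E_0$. Then~\eqref{trace} gives
\[\int\gamma^2\,d\nu\le9m\int\delta_0^2\,d\nu+o(1).\]

\emph{Comparison of the graphs.} Let $y\in E_\beta$ and $y'\perp E_0$ be unit vectors. By~\eqref{overlap} and~\eqref{inrange},
\[\tfrac12|y\cdot\bar y'|\le|\langle e_\beta y,e_0y'\rangle|\le3\delta_\beta+\gamma.\]
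Let $\vartheta(x_*,\z)$ be the supremum of $|y\cdot\bar y'|$ over all such pairs. It is independent of $\tau$, and
\[\int\vartheta^2\,d\nu\le C\int(\delta_0^2+\delta_\beta^2)\,d\nu+o(1)\]
uniformly in $x_*$. Integrate in $x_*$ and let $\tau\to\infty$. We find that $\vartheta=0$, that is, $E_\beta=E_0$, almost everywhere.

In particular $g_\beta(x_0,\z)=g(x_0,\z)$ for almost every $x_0\in B_1$ and $\z$ with $|\Re\z|<1$. Homogeneity removes the restriction on $\z$, and outside $B_1$ both functions equal $J$.
\end{proof}

\section{A Liouville theorem}\label{liouville}
The quadric $\cQ=\cN/\C^*$ is a compact connected K\"ahler manifold of complex dimension $n-2\geq1$. If $J=I$, put $G=(1,g)$. If $J=0$, fix a coordinate $\z_l$ and put $G=(1,\z_lg)$. In both cases $G$ is a measurable map from $B\times\cQ$ to $\C^{1+m^2}$.

\begin{proposition}\label{const}
The function $G$ is independent of $\z$.
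\end{proposition}
\begin{proof}
For fixed $\xi$, let $\Phi=\xi\cdot\phi_\beta$, so that $\z=\na\Phi$. With $\omega=\na\log\lambda$, the Christoffel symbols of the metric $\lambda^2dx^2$ give
\[\partial_i\partial_j\Phi=\omega_i\z_j+\omega_j\z_i-(\omega\cdot\z)\delta_{ij}.\]
Let $\omega^\perp$ be the component of $\omega$ normal to the $\z$-planes. Then
\[(\z\cdot\na)\z=0,\qquad(\z\cdot\na)\bar\z=|\z|^2\omega^\perp+2(\omega\cdot\z)\bar\z.\]
Thus the vector field $\lambda^2\xi\cdot\na_y$, written in the variables $(x,\z)$, is
\[X_\beta=\z\cdot\na_x+\big(|\z|^2\omega^\perp+2(\omega\cdot\z)\bar\z\big)\cdot\partial_{\bar\z}.\]
Take $\beta$ to be a fixed small multiple of each of the $n$ coordinate vectors in turn. The corresponding vectors $\omega=-2\lambda(\beta+|\beta|^2x)$ form a basis of $\R^n$ at each point of $\overline B$. Hence the differences $X_\beta-X_0$ span the $(0,1)$ tangent space of $\cQ$.

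By Proposition~\ref{tangent}, the same function $G$ solves a transport equation along the leaves of $X_0$ and along those of each $X_\beta$. Since $X_\beta\z_l=0$, equation~\eqref{geq} shows that the derivatives along the leaves satisfy
\begin{equation}\label{samederiv}
X_\beta G=X_0G,\qquad|X_\beta G|\le C|\z|\,a\,|G|
\end{equation}
almost everywhere.

Put $t=|G|^2$. Apply Lemma~\ref{band} on each $\xi$-plane in the variable $y=\phi_\beta(x)$, and integrate over the planes and over $\xi$. This gives
\[\frac1M\iint_{M\le t\le2M}\frac{|X_\beta G|^2+|\bar X_\beta G|^2}{|\z|^2}\le C\iint_{t\geq M/2}a(x)^2=:\e_M,\]
where the integrals are over subsets of $B\times\cQ$. Since $a\in L^2$ and $t$ is finite almost everywhere, $\e_M\to0$ as $M\to\infty$.

Let $\Psi$ be smooth and compactly supported. By the last estimate and Fubini's theorem, the derivatives of $\Psi(G)$ along $X_\beta$ and $\bar X_\beta$, in the sense of distributions, are locally square integrable and are given by the chain rule. Taking differences, we find that $\Psi(G(x,\cdot))\in H^1(\cQ)$ for almost every $x$. Its differential is given by the chain rule in terms of a measurable one-form $dG$ on $\cQ$. By~\eqref{samederiv} this form has type $(1,0)$, and
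\begin{equation}\label{vertical}
\frac1M\iint_{M\le t\le2M}|dG|^2\le C\e_M.
\end{equation}

Let $\chi\geq0$ equal $1$ on $[0,M]$, vanish on $[2M,\infty)$, and satisfy $|\chi'|\le C/M$. The form $t^{-1}\chi(t)\bar G\cdot dG$ is a sum of terms $\Psi_1(G)\,d\Psi_2(G)$ with $\Psi_1,\Psi_2$ smooth and compactly supported. If $\varpi$ is the K\"ahler form, then $\int_\cQ df_1\wedge df_2\wedge\varpi^{n-3}=0$ for all $f_1,f_2\in H^1(\cQ)$. The calculation~\eqref{exact} therefore gives
\[\iint\big(t^{-1}\chi(t)|dG^\perp|^2+\chi'(t)|dG^\parallel|^2\big)=0.\]
By~\eqref{vertical}, the integral of the second term tends to zero as $M\to\infty$. Hence $dG^\perp=0$, so that $dG$ is a multiple of $G$. The first component of $G$ is $1$ and that of $dG$ is $0$, so $dG=0$. Thus every $\Psi(G)$ is independent of $\z$, and so is $G$.
\end{proof}

\section{Proof of the main theorem}\label{proof}
\begin{proof}[Proof of Theorem~\ref{main}]
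After a dilation we may assume that $\overline\Omega\subset B_0$. By Lemma~\ref{glue}, the system with $(A',q')=(A_2,q_2)$, $(A'',q'')=(A_1,q_1)$ and $w=0$ is linked, with $J=I$. Proposition~\ref{const} shows that $g(x,\z)=g(x)$ almost everywhere.

For almost every $\z$, equation~\eqref{geq} now holds with the same $g$ for both $\z$ and $\bar\z$. So on almost every $\z$-plane, the tangential components of
\begin{equation}\label{parallel}
\na g+iA_1g-igA_2
\end{equation}
vanish. On such a plane $h=g^*g-I$ satisfies $\na h=i[h,A_2]$ tangentially, and therefore $\tr h^2$ is constant. It vanishes outside $B_0$, so $g$ is unitary.

In particular $g$ is bounded. By Fubini's theorem, the product of~\eqref{parallel} with $\z$ vanishes as a distribution on $\R^n$ for almost every $\z$. These vectors span $\C^n$, so~\eqref{parallel} vanishes and $g\in H^1_{\rm loc}$. On the connected set $\R^n\setminus\overline\Omega$ we have $\na g=0$, hence $g=I$. This proves the first assertion.

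Suppose now that $q_1,q_2\in L^2$. We have $\na_{A_1}(gu)=g\na_{A_2}u$, first for smooth $u$ and then for all $u\in H^1_{A_2}$ by density. The same holds for $g^{-1}$ with the indices exchanged. So multiplication by $g$ identifies the solutions for $(A_2,q_2)$ with those for $(A_1,q')$, where $q'=gq_2g^{-1}$, and it does not change them outside $\Omega$.

By Lemma~\ref{glue}, each solution of $L_{A_1,q'}u'=0$ therefore agrees outside $\Omega$ with a solution of $L_{A_1,q_1}u_1=0$. The function $u''=\tau(u_1-u')$ vanishes outside $\Omega$ and satisfies
\[L_{A_1,q_1}u''+\tau wu'=0,\qquad w=q_1-q'\in L^2\cap L^{n/2}.\]
We have obtained a linked system with $J=0$. Let $\hat g(x,\z)$ be its solution of~\eqref{geq}. By Proposition~\ref{const}, both $\z_1\hat g$ and $\z_2\hat g$ are independent of $\z$. The ratio $\z_1/\z_2$ is not essentially constant on $\cN$, so $\hat g=0$. Equation~\eqref{geq} now gives $w=0$, that is, $q_2=g^{-1}q_1g$.
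\end{proof}

\begin{remark*}
The assumption on Dirichlet eigenvalues served only to define $\Lambda_{A,q}$ and to prove Lemma~\ref{glue}. If the coefficients vanish near $\partial\Omega$, the conclusion of that lemma follows directly from equality of the sets of Cauchy data. In that case the theorem holds for Cauchy data without any spectral assumption.
\end{remark*}

\end{document}
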